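\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Free boundaries in supercritical obstacle problems]{Optimal regularity of the free boundary in\\ supercritical parabolic obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem for $\p_t+L$, where $L$ is an integro-differential operator of order less than one, such as $(-\Delta)^s$ with $s\in(0,\frac12)$. Ros-Oton and Torres-Latorre proved that solutions are $C^{1,1}$ for positive times and that the free boundary is $C^{1,1-2s}$.

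We prove that the free boundary is $C^{1,1}$, and that this is optimal: for the fractional Laplacian there are $C^\infty$ obstacles whose free boundary fails to be $C^2$ at a \emph{regular} point. We also show that solutions are $C^{1,1}$ up to the initial time as soon as the obstacle is $C^{1,1}$. For nonnegative obstacles, both regularity results hold for every positive kernel of finite variation. Finally, for the fractional Laplacian and smooth obstacles, we show that time slices of the free boundary are $C^\infty$ near regular points, and that in dimensions $n\le5$ there are no singular points at almost every time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the free boundary $\p\{u>\varphi\}$ in the parabolic obstacle problem
\begin{equation}\label{eq:pb}
\left\{\begin{array}{rcll}
\min\{\p_tu+Lu,\ u-\varphi\}&=&0&\text{in }\R^n\times(0,\infty)\\
u(\cdot,0)&=&\varphi&\text{in }\R^n,
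\end{array}\right.
\end{equation}
where
\[
Lu(x)=\int_{\R^n}\big(u(x)-u(x+y)\big)K(y)\dd y.
\]
The model cases are the fractional Laplacian $(-\Delta)^s$ with $s<\frac12$ and, more generally, the kernels with
\begin{equation}\label{eq:ell}
\lambda|y|^{-n-2s}\le K(y)\le\Lambda|y|^{-n-2s},\qquad 0<\lambda\le\Lambda,\quad s\in(0,\tfrac12).
\end{equation}
This range is called \emph{supercritical}, because $\p_t$ has higher order than $L$. Much of what we do requires only
\begin{equation}\label{eq:K}
K>0\ \text{ a.e.},\qquad \int_{\R^n}\min\{1,|y|\}K(y)\dd y<\infty .
\end{equation}
Then $-L$ generates a pure jump L\'evy process of finite variation, and \eqref{eq:pb} is the optimal stopping problem used to price American options; see \cite{CT04,CF13}. Condition \eqref{eq:K} allows nonsymmetric, tempered and integrable kernels.

\subsection{The local and the elliptic cases}
In most obstacle problems with smooth data, the free boundary is $C^\infty$ near its regular points. For $\Delta$ and $\p_t-\Delta$ this goes back to Caffarelli \cite{Caf77} and Kinderlehrer and Nirenberg \cite{KN77}. For the elliptic problem for $(-\Delta)^s$, the $C^{1,\alpha}$ regularity obtained in \cite{CSS08} was raised to $C^\infty$ in \cite{JN17,KRS19}, and \cite{AR20} treats more general operators.

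Singular points are expected to be rare. In the Stefan problem they are absent at almost every time if $n\le3$, by Figalli, Ros-Oton and Serra \cite{FRS24}, and if $n=4$, by Colombo \cite{Col25}. See \cite{CCT26} for the thin Stefan problem.

\subsection{The parabolic case}
The regularity theory for \eqref{eq:pb} began with Caffarelli and Figalli \cite{CF13}. Near regular points, the free boundary is $C^{1,\alpha}$ if $s>\frac12$ \cite{BFR18} and if $s=\frac12$ \cite{FRS23}. For $s>\frac12$, Kukuljan \cite{Kuk22} improved this to $C^{2,\alpha}$. Time-dependent obstacles are studied in \cite{ACM26}.

For $s<\frac12$, the strongest results we know are those of Ros-Oton and Torres-Latorre \cite{RT24}. For even kernels satisfying \eqref{eq:ell} and $\varphi\in C^{2,1}_c(\R^n)$, they proved that:
\begin{itemize}
\item $u$ is $C^{1,1}$ in $\R^n\times[t_1,T]$ for all $0<t_1<T$;
\item the free boundary is a graph $\{t=\Gamma(x)\}$ with $\Gamma\in C^{1,1-2s}$;
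\item at almost every time, the singular set has dimension at most $n-2+2s$.
\end{itemize}
As in \cite{RT24}, a free boundary point $(x_0,\Gamma(x_0))$ is \emph{regular} if $\nabla\Gamma(x_0)\ne0$, and \emph{singular} otherwise. We write $\Sigma_t$ for the set of singular points at time $t$. The optimal regularity of $\Gamma$ was left open.

We also note that $H=-Lu$ solves $\p_tH+L(H_+)=0$. This is the one-phase fractional Stefan problem of \cite{DEV21}, whose selfsimilar solution is analysed in \cite{LV25}.

\subsection{Main results}
Our standing hypothesis is
\begin{equation}\label{H}\tag{H}
\begin{gathered}
K\text{ satisfies \eqref{eq:K}},\qquad \varphi\in C^{1,1}_c(\R^n),\quad\varphi\not\equiv0,\\
\text{and either $\varphi\ge0$ or $K$ satisfies \eqref{eq:ell}.}
\end{gathered}
\end{equation}
It contains the setting of \cite{RT24}. We begin with the regularity of solutions.

\begin{thm}\label{thm:1}
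Assume \eqref{H}, and let $u$ be the solution of \eqref{eq:pb}. Then $u\in C^{1,1}(\R^n\times[0,T])$ for every $T>0$.
\end{thm}

Compared with \cite{RT24}, the estimate reaches $t=0$, needs one derivative less on the obstacle, and allows more kernels. The assumption $\varphi\in C^{1,1}$ is necessary, since $u(\cdot,0)=\varphi$. The integrability in \eqref{eq:K} cannot be dropped: for $L=\sqrt{-\Delta}$, solutions are not $C^{1,1}$ at regular points \cite{FRS23}.

Our central result is that the free boundary is as regular as the solution. Set
\[
\Gamma(x)=\sup\{t\ge0:u(x,t)=\varphi(x)\}\in[0,\infty],\qquad \D=\{0<\Gamma<\infty\}.
\]

\begin{thm}\label{thm:2}
Assume \eqref{H} and $\varphi\in C^{2,1}_c(\R^n)$, and let $u$ be the solution of \eqref{eq:pb}. Then:
\begin{itemize}
\item The set $\D$ is open, $\p\{u>\varphi\}\cap\{t>0\}$ is the graph of $\Gamma$ over $\D$, and
\[\Gamma\in C^{1,1}_{\rm loc}(\D).\]
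\item For almost every $t>0$ we have $\mathcal H^{n-2}(\Sigma_t)=0$. If $n\le2$, this means that $\Sigma_t=\emptyset$.
\end{itemize}
\end{thm}

One might expect $\Gamma$ to be $C^\infty$ near regular points when the data are smooth. This is false, and Theorem \ref{thm:2} is optimal.

\begin{thm}\label{thm:3}
Under the hypotheses of Theorem \ref{thm:2}, let $(x_0,t_0)$ be a regular free boundary point. Then $\nabla\Gamma$ is differentiable at $x_0$ if and only if $\{\Gamma=t_0\}$ has zero Lebesgue measure.

Moreover, for all $n\ge1$ and $s\in(0,\frac12)$ there is $\varphi\in C_c^\infty(\R^n)$ such that, for $L=(-\Delta)^s$, the free boundary is not $C^2$ near one of its regular points.
\end{thm}

The obstruction is nonlocal. If a set of positive measure leaves the obstacle at time $t_0$, every regular point feels it at that same time, however far away it is. The next result shows that singular points occurring at the same time are the only obstruction, and that they do not affect the time slices.

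\begin{thm}\label{thm:4}
Let $L=(-\Delta)^s$ with $s\in(0,\frac12)$, let $0\not\equiv\varphi\in C_c^\infty(\R^n)$, and let $(x_0,t_0)$ be a regular free boundary point. Then:
\begin{itemize}
\item[(i)] The slice $\{\Gamma=t_0\}$ is a $C^\infty$ hypersurface of $\R^n$ near $x_0$.
\item[(ii)] If $\varphi\ge0$ and $\Sigma_{t_0}=\emptyset$, then $\Gamma$ is $C^\infty$ near $x_0$.
\end{itemize}
\end{thm}

It remains to ask how often singular points appear.

\begin{thm}\label{thm:5}
Let $L=(-\Delta)^s$ with $s\in(0,\frac12)$, and let $0\not\equiv\varphi\in C_c^\infty(\R^n)$. Then:
\begin{itemize}
\item If $n\le5$, then $\displaystyle\dim_{\mathcal H}\{t>0:\Sigma_t\ne\emptyset\}\le\frac{n}{6-2s}<1$.
\item If $n\ge6$, then $\dim_{\mathcal H}\Sigma_t\le n-6+2s$ for almost every $t>0$.
\end{itemize}
\end{thm}

In particular, if $n\le5$ and $\varphi\ge0$, the free boundary is $C^\infty$ in space and time outside a closed set of times of measure zero. We have not been able to decide whether this holds for $n\ge6$, and we do not claim that the bounds in Theorem \ref{thm:5} are sharp.

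\begin{obs}
From \cite{RT24} we take the identity $u_t=(Lu)^-$, the plan of first proving that $\Gamma$ is Lipschitz, and the conical barrier of Lemma \ref{lem:barrier}. The step that gives Theorem \ref{thm:2} is to apply this barrier to increments of $\nabla_{x,t}(u-\varphi)$ \emph{along} the free boundary.

Theorem \ref{thm:4} uses the parameter trick of Angenent \cite{Ang90}, localized as in \cite{EPS03}. Theorem \ref{thm:5} combines a stratification in the spirit of \cite{FRS24} with Yomdin's approach to Sard's theorem \cite{Yom83}. Sard's theorem is applied to a melting time also in \cite{CCT26}.
\end{obs}

\subsection{Plan of the paper}
Section \ref{s:prel} contains the maximum principle and the construction of solutions. Theorem \ref{thm:1} is proved in Section \ref{s:sol}, and Theorems \ref{thm:2} and \ref{thm:3} in Section \ref{s:fb}. Section \ref{s:smooth} treats regular points and Section \ref{s:sing} singular points. Two technical lemmas are postponed to Appendix \ref{s:app}.

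\section{Preliminaries}\label{s:prel}

We write $p=(x,t)$, and $\nabla$ is the gradient in $x$. H\"older norms in space-time refer to the Euclidean distance. Set
\[
\omega(r)=\int_{\R^n}\min\{r,|y|\}K(y)\dd y .
\]
By \eqref{eq:K}, $\omega(r)\to0$ as $r\to0$ and $\omega(r)/r\to0$ as $r\to\infty$. Under \eqref{eq:ell}, $\omega(r)\asymp r^{1-2s}$. If $g(x,t)$ is bounded and $M$-Lipschitz, then $Lg$ is bounded and
\begin{equation}\label{eq:mod}
|Lg(p)-Lg(p')|\le2M\omega(|p-p'|).
\end{equation}
The positivity of $K$ is not used in this section; $K\ge0$ is enough.

\subsection{The maximum principle}
Whenever we evaluate $(\p_t+L)\zeta$ at a point, we mean that the left derivative in $t$ exists there and that the integral converges absolutely.

\begin{lem}\label{lem:mp}
Let $\zeta$ be bounded and continuous in $S=\R^n\times[t_1,t_2]$, with $\zeta(\cdot,t_1)\le0$. If $(\p_t+L)\zeta\le0$ at every point where $\zeta>0$, then $\zeta\le0$ in $S$.
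\end{lem}

\begin{proof}
Suppose that $M=\sup\zeta>0$. Let $\chi_R=\min\{1,|x|/R\}$, so that $|L\chi_R|\le\omega(R)/R$. For $\eps$ small and then $R$ large, $\zeta-\eps(t-t_1)-M\chi_R$ attains a positive maximum, at a point with $t>t_1$. There $\zeta>0$ and $(\p_t+L)\zeta\ge\eps-M\omega(R)/R>0$, a contradiction.
\end{proof}

In particular, if $|(\p_t+L)\zeta|\le M$ in a set $U\subset S\cap\{t>t_1\}$, then
\begin{equation}\label{eq:mp}
\sup_S|\zeta|\le\sup_{S\setminus U}|\zeta|+M(t_2-t_1).
\end{equation}

\subsection{Solutions}
A solution of \eqref{eq:pb} is a bounded Lipschitz function, $C^1$ in $t$, that satisfies \eqref{eq:pb} pointwise. In the setting of \cite{RT24} it coincides with the viscosity solution used there. Throughout the paper we set
\[
f=-L\varphi,\qquad v=u-\varphi,\qquad w=u_t,\qquad H=-Lu=f-Lv,\qquad\Omega=\{v>0\}.
\]
Lemma \ref{lem:mp}, applied to $v-V$, gives the comparison principle: if $V$ is bounded, Lipschitz and $C^1$ in $t$ on $\R^n\times[0,T]$, then
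\begin{equation}\label{eq:comp}
V\ge0\ \text{ and }\ (\p_t+L)V\ge f\quad\Longrightarrow\quad v\le V.
\end{equation}

\begin{prop}\label{prop:ex}
Let $\varphi$ be bounded and Lipschitz. Then \eqref{eq:pb} has a unique solution. Its Lipschitz norm is at most $C\|\varphi\|_{C^{0,1}}$, with $C$ depending only on $K$. Moreover, $w=H_+$ everywhere, and $H\ge0$ in $\Omega$.
\end{prop}

\begin{proof}
Uniqueness follows from \eqref{eq:comp}.

Suppose that $u$ is bounded for bounded times, $u$ and $H=-Lu$ are continuous, $u(\cdot,0)=\varphi$ and $u_t=H_+$. We claim that $u$ satisfies \eqref{eq:pb}. Clearly $u\ge\varphi$ and $u_t+Lu\ge0$. If $H(x,t)<0$, let $(t',t]\subset(0,\infty)$ be the largest interval on which $H(x,\cdot)<0$. Then $u(x,t')=u(x,t)$ and $u(\cdot,t')\le u(\cdot,t)$, so $H(x,t')\le H(x,t)<0$. Hence $t'=0$ and $u(x,t)=\varphi(x)$. Thus $H\ge0$ in $\Omega$, and the claim follows.

Let $L_j$ have the integrable kernel $K\mathbf 1_{\{|y|>1/j\}}$. The equation $\p_tu_j=(-L_ju_j)_+$ is an ODE with globally Lipschitz right hand side in $C_b(\R^n)$. Its solution with $u_j(\cdot,0)=\varphi$ solves the obstacle problem for $L_j$, by the claim. Using Lemma \ref{lem:mp} to compare $u_j$ with $\sup\varphi$ and with $u_j(\cdot+h,\cdot)+\|\nabla\varphi\|_\infty|h|$, we get $|u_j|\le\|\varphi\|_\infty$ and $|\nabla u_j|\le\|\nabla\varphi\|_\infty$. Therefore $|\p_tu_j|\le|L_ju_j|\le C\|\varphi\|_{C^{0,1}}$.

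A subsequence converges locally uniformly to some $u$, and $L_ju_j\to Lu$ pointwise by dominated convergence. So $u=\varphi+\int_0^tH_+$, and $H$ is continuous by \eqref{eq:mod}. The claim now applies to $u$.
\end{proof}

Since $w\ge0$, we have $\Omega=\{t>\Gamma(x)\}$. We call the points with $0<t\le\Gamma(x)$ \emph{contact points}. At such points $v=w=0$ and $H\le0$.

\section{Optimal $C^{1,1}$ regularity of solutions}\label{s:sol}

In this section we assume \eqref{H} and fix $T>0$. The function $f$ is $C^1$, with bounded gradient $-L\nabla\varphi$. It is positive at a minimum point of $\varphi$, so we may fix a ball $B_*$ and $c_*>0$ with $f\ge2c_*$ in $B_*$. Let $\operatorname{supp}\varphi\subset B_R$. All constants in this section depend only on
\begin{equation}\label{eq:dep}
K,\quad T,\quad R,\quad B_*,\quad c_*,\quad\text{and an upper bound for }\|\varphi\|_{C^{1,1}}.
\end{equation}

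Fix $\eta\in C_c^\infty(B_*)$ with $0\le\eta\le c_*$ and $\eta\not\equiv0$. Since $K>0$, we have $-L\eta>0$ wherever $\eta=0$. Thus $\{L\eta\ge0\}$ is a compact subset of $\{\eta>0\}$, and for $A$ large
\[
\eta_*:=A\eta-L\eta>0\quad\text{in }\R^n.
\]

We first show that the free boundary is a Lipschitz graph up to $t=0$; compare with \cite[Proposition 4.1]{RT24}.

\begin{prop}\label{prop:lip}
Assume \eqref{H}. Then $w\ge e^{-At}\eta$, and $\min\{\Gamma,T\}$ is Lipschitz in $\R^n$, with some constant $C_0\ge1$.
\end{prop}

\begin{proof}
By \eqref{eq:mod}, there is $\delta_0>0$ such that $H\ge c_*$ in $B_*\times[0,\delta_0]$. Hence $v(x,t+\delta)\ge v(x,\delta)\ge\delta\eta(x)$ for $0<\delta\le\delta_0$. The function
\[
V(x,t)=v(x,t+\delta)-\delta e^{-At}\eta(x)
\]
therefore satisfies $V\ge0$ and $(\p_t+L)V\ge f+\delta e^{-At}\eta_*$. By \eqref{eq:comp} we get $v\le V$, and letting $\delta\to0$ gives $w\ge e^{-At}\eta$.

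Now let $|h|$ be small and take $\delta=C_0|h|$. The translate $v(\cdot+h,\cdot)$ solves the same problem as $v$, with $f(\cdot+h)$ in place of $f$.

If \eqref{eq:ell} holds, then $\eta_*\ge c(1+|x|)^{-n-2s}$ and $|\nabla f|\le C(1+|x|)^{-n-2s}$. For $C_0$ large we get $(\p_t+L)V\ge f(\cdot+h)$ for $t\le T$, and so
\begin{equation}\label{eq:shift}
v(x+h,t)\le v(x,t+C_0|h|)\qquad\text{for }t\le T.
\end{equation}

If $\varphi\ge0$, let $M=\|\nabla f\|_\infty$ and $b=Mt\min\{1,(|x|-R)_+\}$. Then $(\p_t+L)b\ge M$ outside $B_{R+1}$, and $(\p_t+L)b\ge-C$ everywhere for $t\le T$. For $C_0$ large we get $(\p_t+L)(V+|h|b)\ge f(\cdot+h)$, which yields \eqref{eq:shift} for $x\in B_R$. For $x\notin B_R$ we have $f(x)>0$, and thus $\Gamma(x)=0$.

In both cases $\min\{\Gamma(x),T\}\le\min\{\Gamma(x+h),T\}+C_0|h|$ for all $x$ and all small $h$.
\end{proof}

Given $p_0=(x_0,t_0)$ and $\rho>0$, define
\[
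\mathcal C_{p_0}=\{t-t_0>-C_0|x-x_0|\},\qquad
\psi(x,t)=\min\big\{\rho,\ (t-t_0+2C_0|x-x_0|)_+\big\}.
\]
If $p_0$ is a contact point with $t_0\le T$, then $\Omega\cap\{t\le T\}\subset\mathcal C_{p_0}$ by Proposition \ref{prop:lip}. Also,
\begin{equation}\label{eq:psi}
\psi>0\ \text{ in }\mathcal C_{p_0},\qquad \psi\ge\min\{\rho,C_0|x-x_0|\}\ \text{ in }\overline{\mathcal C_{p_0}}.
\end{equation}
Fix $\rho_0\in(0,1]$ with $2C_0\omega(\rho_0)\le\frac12$. The next lemma uses the barrier of \cite[Proposition~4.5]{RT24}.

\begin{lem}\label{lem:barrier}
Let $\rho\le\rho_0$, $S=\R^n\times[t_1,t_2]$ and $U\subset S\cap\mathcal C_{p_0}\cap\{t>t_1\}$. Let $\zeta\in C(S)$ satisfy
\[
|\zeta|\le M\ \text{ in }S,\qquad|(\p_t+L)\zeta|\le M\ \text{ in }U,\qquad|\zeta|\le M'\psi+\eps\ \text{ in }S\setminus U,
\]
with $M,M',\eps\ge0$. Then $|\zeta|\le(M'+2M/\rho)\psi+\eps$ in $S$.
\end{lem}

\begin{proof}
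Let $N=M'+2M/\rho$. The function $\pm\zeta-N\psi-\eps$ can be positive only at points of $U$ where $0<\psi<\rho$. There $\p_t\psi=1$ and $|L\psi|\le2C_0\omega(\rho)\le\frac12$, so $(\p_t+L)(N\psi)\ge N/2\ge M$. Lemma \ref{lem:mp} gives the result.
\end{proof}

With this barrier, the regularity of $u$ follows from the maximum principle.

\begin{proof}[Proof of Theorem \ref{thm:1}]
We work in $S=\R^n\times[0,T]$. For $\tau>0$, the function $w_\tau=(v(x,t+\tau)-v(x,t))/\tau$ is Lipschitz and solves $(\p_t+L)w_\tau=0$ in $\Omega$. Since $w=H_+$ is uniformly continuous, $w_\tau\to w$ uniformly as $\tau\to0$.

\textit{Step 1.} Let $p_0\in S$ be a contact point. We claim that
\begin{equation}\label{eq:growth}
w(x,t)\le C\big(|x-x_0|+(t-t_0)_+\big)\quad\text{in }S.
\end{equation}
Take $\rho=\rho_0$. Outside $\Omega$ we have $w=0$, except at the points $(x,0)$ with $\Gamma(x)=0$. These belong to $\overline{\mathcal C_{p_0}}$. As $f(x_0)\le0$, at such points $w=f_+\le C\min\{1,|x-x_0|\}\le C\psi$ by \eqref{eq:psi}. We apply Lemma \ref{lem:barrier} to $w_\tau$, with $U=\Omega\cap S$ and $\eps=\|w_\tau-w\|_\infty$. Letting $\tau\to0$ gives \eqref{eq:growth}.

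\textit{Step 2.} The function $w_\tau(x+h,t)-w_\tau(x,t)$ solves the homogeneous equation where both points lie in $\Omega$. Elsewhere, either $t=0$ or one of the two is a contact point. In both cases $|w(x+h,t)-w(x,t)|\le C|h|$, by the regularity of $f$ and by \eqref{eq:growth}. Using \eqref{eq:mp} and letting $\tau\to0$, we find that $w$ is Lipschitz in $x$. Then $H_t=-Lw$ is bounded, so $w=H_+$ is Lipschitz in $t$ as well.

\textit{Step 3.} Similarly, $\zeta=u(x+h,t)+u(x-h,t)-2u(x,t)$ solves the homogeneous equation where the three points lie in $\Omega$, and $|\zeta|\le C|h|^2$ at $t=0$. Suppose that one of the three is a contact point, and let $(x',t)$ be any of them. Then $t-\Gamma(x')\le2C_0|h|$, and $w(x',\cdot)\le C|h|$ on $[0,t]$ by \eqref{eq:growth}. So $v(x',t)\le C|h|^2$, and again $|\zeta|\le C|h|^2$. By \eqref{eq:mp}, $|D^2_xu|\le C$ in $S$. Together with Step 2, this shows that $\nabla_{x,t}u$ is Lipschitz.
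\end{proof}

From now on we write
\[
z=\nabla_{x,t}v,\qquad F=(\nabla f,0).
\]
The map $z$ is bounded and Lipschitz for $t\le T$, and it vanishes at contact points.

\begin{cor}\label{cor:C1}
Assume \eqref{H}. Then $H\in C^1$, and $\nabla_{x,t}H=F-Lz$ has modulus of continuity $C\omega$ for $t\le T$. Moreover:
\begin{itemize}
\item $z_t=\nabla_{x,t}H$ in $\Omega$, that is, $(\p_t+L)z=F$ in $\Omega$.
\item $H_t\ge e^{-At}\eta_*>0$ at contact points, and $H<0$ for $t<\Gamma(x)$.
\item $\D$ is open, $\Gamma\in C^1(\D)$, and on its graph $H=0$ and $\nabla\Gamma=-\nabla H/H_t$.
\end{itemize}
\end{cor}

\begin{proof}
The first assertion follows from $\nabla_{x,t}H=-L\nabla_{x,t}u$ and \eqref{eq:mod}. In $\Omega$ we have $v_t=H\in C^1$, which gives the first item.

At a contact point, $\eta(x)=0$ by Proposition \ref{prop:lip}, and
\[
H_t=\int w(x+y,t)K(y)\dd y\ge e^{-At}\int\eta(x+y)K(y)\dd y=e^{-At}\eta_*(x).
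\]
Since $H\le0$ at contact points, the second item follows.

Finally, $\D$ is open by Proposition \ref{prop:lip}. As $H\ge0$ in $\Omega$, we have $H(x,\Gamma(x))=0$ for $x\in\D$, and the implicit function theorem applies.
\end{proof}

\section{Optimal regularity of the free boundary}\label{s:fb}

\subsection{The $C^{1,1}$ estimate}
Here we assume \eqref{H} and $\varphi\in C^{2,1}_c$. Then $F$ is $C^1$ with bounded derivative. For $x\in\D$ set
\begin{equation}\label{eq:G}
G(x)=(G',G_{n+1})(x):=\nabla_{x,t}H(x,\Gamma(x))=F(x)+\int z(x+y,\Gamma(x))K(y)\dd y,
\end{equation}
so that $\nabla\Gamma=-G'/G_{n+1}$.

The key estimate compares $z$ with its translate by a vector joining two free boundary points.

\begin{lem}\label{lem:tang}
Let $B$ be a ball with $\overline B\subset\D$. There are $C,\rho_1>0$ with the following property. Let $\rho\le\rho_1$ and $B_\rho(x_0)\cup B_\rho(x_0+h)\subset B$, and set
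\[
t_0=\Gamma(x_0),\qquad k=(h,\Gamma(x_0+h)-t_0),\qquad m=\sup_{B_\rho(x_0)}|\nabla\Gamma(\cdot+h)-\nabla\Gamma|.
\]
Then, with $\psi$ the barrier associated with $p_0=(x_0,t_0)$ and $\rho$,
\[
|z(p+k)-z(p)|\le C\Big(m+\frac{|h|}{\rho}\Big)\psi(p)\qquad\text{in }S=\R^n\times[t_0-\rho,t_0+\rho].
\]
\end{lem}

\begin{proof}
Take $T=\sup_B\Gamma+2$ and $\rho_1=\min\{\rho_0,\frac12\inf_B\Gamma\}$. Let $\zeta=z(\cdot+k)-z$ and
\[
U=\{p\in S:\ t>t_0-\rho,\ p\in\Omega,\ p+k\in\Omega\}.
\]
Then $|\zeta|\le C|h|$ in $S$, and $|(\p_t+L)\zeta|=|F(x+h)-F(x)|\le C|h|$ in $U$.

Let $p\in S\setminus U$ with $\zeta(p)\ne0$. Then $p\in\Omega$ or $p+k\in\Omega$. Since both $p_0$ and $p_0+k$ are contact points, $p\in\mathcal C_{p_0}$ in either case.

If $\psi(p)=\rho$, then $|\zeta(p)|\le C|h|\psi(p)/\rho$. Otherwise $C_0|x-x_0|\le\psi(p)<\rho$ by \eqref{eq:psi}, so that $x\in B_\rho(x_0)$ and $t>t_0-\rho$. Hence exactly one of $p$ and $p+k$ lies in $\Omega$. Its height above the graph of $\Gamma$ is at most
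\[
|\Gamma(x+h)-\Gamma(x)-\Gamma(x_0+h)+\Gamma(x_0)|\le m|x-x_0|.
\]
As $z$ is Lipschitz and vanishes on the graph, $|\zeta(p)|\le Cm\psi(p)$. We conclude by applying Lemma \ref{lem:barrier} to each component of $\zeta$.
\end{proof}

Integrating this bound against $K$ produces the small factor $\omega(\rho)$, which lets us absorb $m$.

\begin{proof}[Proof of Theorem \ref{thm:2}]
The free boundary in $\{t>0\}$ is the graph of $\Gamma$ over $\D$ by Proposition \ref{prop:lip}.

In the setting of Lemma \ref{lem:tang} we have $\psi(x_0+y,t_0)\le2C_0\min\{\rho,|y|\}$. In $B$, the map $G$ is bounded and $G_{n+1}\ge c>0$. So \eqref{eq:G} gives
\begin{equation}\label{eq:abs}
|\nabla\Gamma(x_0+h)-\nabla\Gamma(x_0)|\le C|G(x_0+h)-G(x_0)|\le C\omega(\rho)\,m+\frac{C|h|}{\rho},
\end{equation}
with $C$ independent of $\rho$ and $h$.

Write $B=B_{2r}(\bar x)$, fix $|h|<r$, and set
\[
d(x)=r-|x-\bar x|,\qquad\Theta=\sup_{x\in B_r(\bar x)}d(x)\,|\nabla\Gamma(x+h)-\nabla\Gamma(x)|<\infty .
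\]
For $x_0\in B_r(\bar x)$ we choose $\rho=\eps d(x_0)$, with $\eps\le\min\{\frac12,\rho_1/r\}$. Then $m\le2\Theta/d(x_0)$, and \eqref{eq:abs} yields
\[
\Theta\le C\omega(\eps r)\,\Theta+C|h|/\eps .
\]
For $\eps$ small we obtain $\Theta\le C|h|$. Hence $\Gamma\in C^{1,1}_{\rm loc}(\D)$.

The bound on $\Sigma_t$ follows by localization from the Dubovitski\u\i--Sard theorem in H\"older classes \cite{FKR20}: if $g\in C^{1,1}(\R^n)$, then $\mathcal H^{n-2}(\{g=t,\ \nabla g=0\})=0$ for almost every $t$, where $\mathcal H^\mu$ is the counting measure when $\mu\le0$.
\end{proof}

We now know that $m\le C|h|$. So Lemma \ref{lem:tang}, with a fixed small $\rho$, gives
\begin{equation}\label{eq:tang}
|z(p+k)-z(p)|\le C|h|\min\{1,|p-p_0|\}\qquad\text{for }|t-t_0|\le\rho,\ |h|\le\rho,
\end{equation}
uniformly for $x_0$ in compact subsets of $\D$. In particular, $G$ is locally Lipschitz.

\subsection{Optimality}
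We first compute the one-sided second derivatives of $\Gamma$.

\begin{prop}\label{prop:jump}
Assume \eqref{H} and $\varphi\in C^{2,1}_c$, and let $(x_0,t_0)$ be a regular point. There is a matrix $M$ such that, for all $e\in\R^n$,
\[
\lim_{\tau\downarrow0}\frac{\nabla\Gamma(x_0+\tau e)-\nabla\Gamma(x_0)}{\tau}=Me-\frac{\mu\,(\nabla\Gamma(x_0)\cdot e)_+}{H_t(x_0,t_0)}\nabla\Gamma(x_0),
\]
where $\mu=\int_{\{\Gamma=t_0\}}H_t(x,t_0)K(x-x_0)\dd x$.
\end{prop}

\begin{proof}
Let $a=\nabla\Gamma(x_0)\cdot e$ and $h=\tau e$, so that $k=\tau(e,a)+O(\tau^2)$. For almost every $x$ we find the limit of $\tau^{-1}\big(z((x,t_0)+k)-z(x,t_0)\big)$.

If $\Gamma(x)>t_0$, the limit is zero.

If $\Gamma(x)<t_0$, then $z_t$ is continuous near $(x,t_0)$, and $z(\cdot,t_0)$ is differentiable at almost every such $x$. There $z$ is differentiable in $(x,t)$, and the limit is linear in $e$.

At almost every $x$ with $\Gamma(x)=t_0$ we have $\nabla\Gamma(x)=0$, and so $G(x)=H_t(x,t_0)e_{n+1}$. Integrating $z_t=\nabla_{x,t}H$ upwards from the graph of $\Gamma$, we get
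\[
z((x,t_0)+k)=(\tau a+o(\tau))_+\,(G(x)+o(1)).
\]
Hence the limit is $a_+H_t(x,t_0)e_{n+1}$.

By \eqref{eq:tang}, we may use dominated convergence in \eqref{eq:G}. The one-sided derivative of $G$ at $x_0$ in the direction $e$ is thus a linear function of $e$ plus $a_+\mu\,e_{n+1}$. The formula follows from $\nabla\Gamma=-G'/G_{n+1}$.
\end{proof}

To build an example with $\mu>0$, we need to prescribe $f$ in a ball while keeping $\varphi$ compactly supported. Let $X=\{g\in C^3(\R^n):\operatorname{supp}g\subset\overline{B_4}\}$.

\begin{lem}\label{lem:inv}
Let $L=(-\Delta)^s$ with $s\in(0,\frac12)$. There are $R>0$ and a bounded linear map $\mathcal S:X\to C^3(\R^n)$ such that $\operatorname{supp}\mathcal Sg\subset B_{2R}$ and $-L\mathcal Sg=g$ in $B_3$. If $g$ is $C^\infty$, so is $\mathcal Sg$.
\end{lem}

\begin{proof}
Let $Ig=c_{n,s}|x|^{2s-n}*g$ be the Riesz potential, so that $LIg=g$. For $R\ge8$, take $\chi\in C_c^\infty(B_{2R})$ with $0\le\chi\le1$ and $\chi=1$ in $B_R$. Fix $\theta\in C_c^\infty(B_4)$ with $\theta=1$ in $B_3$, and set
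\[
Eg(x)=\theta(x)\,L\big((1-\chi)Ig\big)(x)=-\theta(x)\int(1-\chi(y))Ig(y)K(x-y)\dd y .
\]
Then $Eg\in C_c^\infty(B_4)$ and $\|Eg\|_{C^3}\le CR^{-n}\|g\|_\infty$. For $R$ large, $\mathrm{Id}-E$ is invertible on $X$. Let $g'=(\mathrm{Id}-E)^{-1}g$ and $\mathcal Sg=-\chi Ig'$. In $B_3$ we have $-L\mathcal Sg=g'-Eg'=g$. If $g$ is smooth, so is $g'=g+Eg'$, and hence so is $\mathcal Sg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Since $H_t>0$ on the free boundary and $K>0$, we have $\mu=0$ if and only if $|\{\Gamma=t_0\}|=0$. The limit in Proposition \ref{prop:jump} is linear in $e$ exactly in this case. As $\nabla\Gamma$ is Lipschitz, this proves the first part.

For the second part, we construct an obstacle for which $\Gamma$ equals a constant $t_0>0$ on a ball, and which has a regular point at time $t_0$.

\textit{Step 1: a fixed point.} Fix $g_0\in C_c^\infty(B_4)$ such that
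\[
g_0=0\ \text{ in }B_{1/2},\qquad g_0\le0\ \text{ in }B_1,\qquad g_0\le-1\ \text{ in }\overline{B_2}\setminus B_1,
\]
and $g_0=x_1-\frac52$ in $B_{1/4}(\frac52e_1)$. Fix $\theta_1\in C_c^\infty(B_{3/2})$ with $0\le\theta_1\le1$ and $\theta_1=1$ in $B_1$. Let
\[
\mathcal B=\{g\in X:\ \|g-g_0\|_{C^3}\le1,\ g=g_0\text{ outside }B_{3/2}\}.
\]
For $g\in\mathcal B$, let $v_g$ correspond to the obstacle $\mathcal Sg$, and set
\[
N_g(x)=\int_{|y|>2}v_g(y,t_0)K(x-y)\dd y\quad(x\in B_2),\qquad\mathcal Mg=g_0-\theta_1N_g .
\]
By \eqref{eq:comp}, $\|v_g(\cdot,t_0)\|_\infty\le Ct_0$ and
\[
\|v_g(\cdot,t_0)-v_{g'}(\cdot,t_0)\|_\infty\le t_0\|L\mathcal S(g-g')\|_\infty\le Ct_0\|g-g'\|_{C^3}.
\]
Hence, for $t_0$ small, $\mathcal M$ is a contraction of $\mathcal B$. Its fixed point $g$ is $C^\infty$, because $N_g$ is. We take $\varphi=\mathcal Sg\in C_c^\infty(\R^n)$, so that $f=g_0-\theta_1N_g$ in $B_3$.

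The data in \eqref{eq:dep} can be chosen independently of $g\in\mathcal B$, with $T=1$ and $B_*\subset B_{1/4}(\frac52e_1)$. By \eqref{eq:mod} and Corollary \ref{cor:C1},
\begin{equation}\label{eq:close}
\|H(\cdot,t)-f\|_{C^1(\R^n)}\le C\omega(t)\qquad\text{for }t\le1,
\end{equation}
with $C$ independent of $t_0$. We take $t_0$ so small that $C\omega(t_0)<\frac1{16}$.

\textit{Step 2: $\Gamma=t_0$ in $B_{1/2}$.} In $\overline{B_2}\setminus B_1$ we have $f\le-1$. By \eqref{eq:close}, $H<0$ and $v=0$ there for $t\le t_0$. So $V=v\mathbf 1_{\{|x|\ge2\}}$ is Lipschitz for $t\le t_0$, and $0\le V\le v$.

Outside $B_1$ we have $V=v$, and therefore $(\p_t+L)V\ge(\p_t+L)v\ge f$. In $B_1$, since $v$ is nondecreasing in $t$,
\[
(\p_t+L)V\ge-N_g\ge g_0-N_g=f .
\]
By \eqref{eq:comp}, $v=0$ in $B_2\times[0,t_0]$. Then $H(\cdot,t_0)=f+N_g=g_0=0$ in $B_{1/2}$. Since $H<0$ for $t<\Gamma(x)$, we get $\Gamma=t_0$ in $B_{1/2}$.

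\textit{Step 3: a regular point.} By \eqref{eq:close}, there is $x_0\in B_{1/4}(\frac52e_1)$ with $H(x_0,t_0)=0$ and $\p_1H(x_0,t_0)>0$. The first condition gives $\Gamma(x_0)\le t_0$. There are points arbitrarily close to $x_0$ where $H(\cdot,t_0)<0$, and so $\Gamma\ge t_0$ at them. Thus $\Gamma(x_0)=t_0$ and $\nabla\Gamma(x_0)\ne0$. By the first part, $\nabla\Gamma$ is not differentiable at $x_0$.
\end{proof}

\section{Higher regularity near regular points}\label{s:smooth}

In this section and the next, $L=(-\Delta)^s$ and $\varphi\in C_c^\infty$. All derivatives of $f$ are bounded, and $\nabla_{x,t}H\in C^{1-2s}$ for bounded times.

Fix $\beta\in(0,1-2s)$, and let $\gamma=2s+\beta<1$. Given $S=\R^n\times[t_1,t_2]$ with $t_1>0$, set $\Omega_S=\Omega\cap\{t_1<t\le t_2\}$ and consider the Banach space
\[
\mathcal Z=\big\{Z\in C^\gamma(S):\ Z=0\text{ in }S\setminus\Omega_S,\ \ \p_tZ\in C^\beta(\Omega_S)\big\}.
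\]

We shall change variables by maps $\Phi=\mathrm{id}+\phi$, with $\phi$ small in $C^{1,\beta}(\R^n;\R^n)$. Define
\[
L_\Phi Z(x)=\int\big(Z(x)-Z(x+y)\big)K\big(\Phi(x+y)-\Phi(x)\big)\det D\Phi(x+y)\dd y,
\]
so that $L_\Phi(Z\circ\Phi)=(LZ)\circ\Phi$.

\begin{lem}\label{lem:LPhi}
The map $\phi\mapsto L_\Phi$ is $C^\infty$ from a neighbourhood of $0$ in $C^{1,\beta}$ to the space of bounded operators $C^\gamma(S)\to C^\beta(S)$. Its derivative $\dot L_\phi$ at $0$ in the direction $\phi$ satisfies
\[
\|\dot L_\phi z\|_{C^\beta(S)}\le C\|\phi\|_{C^1}.
\]
\end{lem}

\begin{proof}
Consider the Banach algebra of continuous functions $a(x,y)$, $y\ne0$, with norm $\|a\|=\sup_y\|a(\cdot,y)\|_{C^\beta}$. Since $\int\min\{r,|y|\}^\gamma K(y)\dd y=Cr^\beta$, the operator with kernel $a(x,y)K(y)$ maps $C^\gamma(S)$ to $C^\beta(S)$ with norm at most $C\|a\|$. For $L_\Phi$ we have
\[
a(x,y)=\Big|\frac y{|y|}+\frac{\phi(x+y)-\phi(x)}{|y|}\Big|^{-n-2s}\det\big(\mathrm{Id}+D\phi(x+y)\big).
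\]
The entries of $(\phi(x+y)-\phi(x))/|y|$ and of $D\phi(x+y)$ are bounded linear functions of $\phi\in C^{1,\beta}$ with values in the algebra, and $a$ is a convergent power series in them. This proves the first claim.

Differentiating at $\phi=0$ and integrating by parts,
\begin{align*}
\dot L_\phi z(x,t)&=\int\big(z(x,t)-z(x+y,t)\big)\operatorname{div}_y\big[(\phi(x+y)-\phi(x))K(y)\big]\dd y\\
&=\int D_xz(y,t)\,(\phi(y)-\phi(x))K(x-y)\dd y.
\end{align*}
In the first line, the kernel is independent of $t$ and bounded by $C\|\phi\|_{C^1}K(y)$. As in \eqref{eq:mod}, this bounds the supremum and the $C^{1-2s}$ seminorm in $t$.

In the second line, $D_xz$ is bounded. The kernel is bounded by $C\|\phi\|_{C^1}|x-y|^{1-n-2s}$, and its $x$-gradient by $C\|\phi\|_{C^1}|x-y|^{-n-2s}$. Splitting the integral at $|x-y|=2|h|$, we bound the increment between $x$ and $x+h$ by $C\|\phi\|_{C^1}|h|^{1-2s}$.
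\end{proof}

We now construct a family of diffeomorphisms that preserve $\Omega$, and show that it depends smoothly on its parameters.

\begin{proof}[Proof of Theorem \ref{thm:4}]
\textit{Step 1: the diffeomorphisms.} Let $E_0=\{x_0\}$ in case (i), and $E_0=\{\Gamma=t_0\}$ in case (ii). In case (ii) the set $\{\Gamma>0\}$ is bounded, because $\varphi\ge0$. So in both cases $E_0$ is compact, and $\nabla\Gamma\ne0$ on it. Choose an open set $W$ with $E_0\subset W\Subset\D$, a vector field $N\in C_c^\infty(\R^n;\R^n)$ with $N\cdot\nabla\Gamma\ge1$ on $\overline W$, and times with $0<t_1<\Gamma<t_2$ on $\overline W$.

For small $\delta>0$, define a compact set $E\subset W$ and a function $\chi(t)$ as follows.
\begin{itemize}
\item In case (i), $E=\overline{B_\delta}(x_0)$ and $\chi\equiv0$.
\item In case (ii), $E=\{|\Gamma-t_0|\le\delta\}$, and $\chi\in C_c^\infty((t_0-\delta,t_0+\delta))$ with $\chi(t_0)=1$.
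\end{itemize}
Let $\mathcal Y=\{\sigma\in C^{1,\beta}(\R^n):\sigma=0\text{ outside }E\}$. Every point of $E$ is within distance $C\delta$ of its complement; in case (ii), follow the flow of $N$. Hence
\begin{equation}\label{eq:thin}
\|\sigma\|_{C^1}\le C\delta^\beta\|\sigma\|_{C^{1,\beta}}\qquad\text{for }\sigma\in\mathcal Y.
\end{equation}

Fix $\xi\in C_c^\infty(\operatorname{int}E)$ with $\xi(x_0)=1$. For small $\theta=(h,\tau)\in\R^n\times\R$, set $\mathcal T_\theta(t)=t+\tau\chi(t)$. For $x\in W$, let $\sigma_\theta(x)$ be the unique small solution of
\begin{equation}\label{eq:sigma}
\Gamma\big(x+\xi(x)h+\sigma_\theta(x)N(x)\big)=\mathcal T_\theta(\Gamma(x)).
\end{equation}
It vanishes outside $E$, and we extend it by zero. By Theorem \ref{thm:2} and the implicit function theorem, $\sigma_\theta$ is bounded in $C^{1,1}$ and depends continuously on $\theta$ in $L^\infty$. By interpolation, $\theta\mapsto\sigma_\theta$ is continuous into $\mathcal Y$. Also $\sigma_0=0$.

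Thus $\Phi_\theta=\mathrm{id}+\xi h+\sigma_\theta N$ is a diffeomorphism of $\R^n$, equal to the identity outside $E$, and $\Gamma\circ\Phi_\theta=\mathcal T_\theta\circ\Gamma$. So $\Psi_\theta(x,t)=(\Phi_\theta(x),\mathcal T_\theta(t))$ preserves $S$ and $\Omega$. Set
\[
Z_\theta=z\circ\Psi_\theta-z .
\]
This vanishes outside $\Omega$. It also vanishes at $t=t_1$, because $\Gamma>t_1$ on $E$. In $\Omega$ we have
\[
\p_t(z+Z_\theta)=\mathcal T_\theta'\,(\nabla_{x,t}H)\circ\Psi_\theta .
\]
Since $z$ is Lipschitz and $\nabla_{x,t}H\in C^{1-2s}$, interpolation shows that $\theta\mapsto Z_\theta$ is continuous into $\mathcal Z^{n+1}$.

\textit{Step 2: the equation.} For $(\theta,\sigma,Z)$ near $0$ in $\R^{n+1}\times\mathcal Y\times\mathcal Z^{n+1}$, put $\Phi=\mathrm{id}+\xi h+\sigma N$ and
\begin{align*}
J=(J',J_{n+1})&=F\circ\Phi-L_\Phi(z+Z)&&\text{in }S,\\
\mathcal N_1&=\p_t(z+Z)-\mathcal T_\theta'\,J&&\text{in }\Omega_S,\\
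\mathcal N_2&=D\Phi^{T}J'(x,\Gamma(x))+\mathcal T'_\theta(\Gamma(x))\,J_{n+1}(x,\Gamma(x))\,\nabla\Gamma(x)&&\text{in }W.
\end{align*}
By Lemma \ref{lem:LPhi}, $\mathcal N=(\mathcal N_1,\mathcal N_2)$ is a $C^\infty$ map with values in $C^\beta(\Omega_S)\times C^\beta(W)$.

At $(\theta,\sigma_\theta,Z_\theta)$ we have $J=(\nabla_{x,t}H)\circ\Psi_\theta$. Hence $\mathcal N_1=0$ there. Moreover, $\mathcal N_2$ is then the gradient of $H(\Phi_\theta(x),\mathcal T_\theta(\Gamma(x)))\equiv0$, so $\mathcal N_2=0$.

\textit{Step 3: the linearization.} We differentiate at the origin in the direction $(0,\sigma,Z)$. Then $\dot J=\mathcal R\sigma-LZ$, where $\mathcal R\sigma=\sigma\,DF\,N-\dot L_{\sigma N}z$. Lemma \ref{lem:LPhi} gives $\|\mathcal R\sigma\|_{C^\beta}\le C\|\sigma\|_{C^1}$. With $G'$ as in \eqref{eq:G},
\begin{align*}
\dot{\mathcal N}_1&=(\p_t+L)Z-\mathcal R\sigma,\\
\dot{\mathcal N}_2&=(N\cdot G')\nabla\sigma+\sigma\,DN^TG'+\dot J'(x,\Gamma(x))+\dot J_{n+1}(x,\Gamma(x))\nabla\Gamma .
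\end{align*}
Here $G'$ is Lipschitz, and $N\cdot G'=-G_{n+1}\,N\cdot\nabla\Gamma\le-c<0$ on $\overline W$. Using Lemma \ref{lem:schauder} in the first equation and solving for $\nabla\sigma$ in the second, we obtain
\begin{align*}
\|Z\|_{\mathcal Z}&\le C\big(\|\dot{\mathcal N}_1\|_{C^\beta}+\|\sigma\|_{C^1}\big),\\
\|\sigma\|_{C^{1,\beta}}&\le C\big(\|\dot{\mathcal N}_2\|_{C^\beta}+\|\sigma\|_{C^1}+\|Z\|_{\mathcal Z}\big).
\end{align*}
These constants do not depend on $\delta$. By \eqref{eq:thin}, if we fix $\delta$ small, then $\|\sigma\|_{C^{1,\beta}}+\|Z\|_{\mathcal Z}\le C\|\dot{\mathcal N}\|_{C^\beta}$.

\textit{Step 4: conclusion.} By Lemma \ref{lem:ift}, $\theta\mapsto\sigma_\theta(x_0)$ is $C^\infty$ near $0$. At $x=x_0$, \eqref{eq:sigma} reads
\[
\Gamma\big(x_0+h+\sigma_{(h,\tau)}(x_0)N(x_0)\big)=t_0+\tau\chi(t_0).
\]
Let $h$ range over $N(x_0)^\perp$. With $\tau=0$, this represents $\{\Gamma=t_0\}$ near $x_0$ as a $C^\infty$ graph, which proves (i). In case (ii) we have $\chi(t_0)=1$, so the whole free boundary near $(x_0,t_0)$ is a $C^\infty$ graph over the variables $(h,\tau)$. Since $\Gamma$ is $C^1$, it is then $C^\infty$ near $x_0$.
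\end{proof}

\section{The singular set}\label{s:sing}

Fix a compact set $E\subset\{x\in\D:\nabla\Gamma(x)=0\}$. All constants below are uniform over $E$, and $r$ is small. For $x_0\in E$ we write $t_0=\Gamma(x_0)$ and $c_{x_0}=H_t(x_0,t_0)\ge c>0$.

\subsection{Expansions at singular points}
By Theorem \ref{thm:2}, $|\Gamma(x)-t_0|\le C_1|x-x_0|^2$ near $x_0$. In particular, the vector $k$ in \eqref{eq:tang} is $(h,O(|h|^2))$. Since $w$ is Lipschitz and vanishes at contact points, we get, for $|t-t_0|\le\rho$,
\begin{equation}\label{eq:w}
w(x,t)\le C(|x-x_0|^2+|t-t_0|),\qquad|\nabla w(x,t)|\le C(|x-x_0|+|t-t_0|).
\end{equation}
Integrating in time from $\Gamma(x)$ to $t_0$,
\begin{equation}\label{eq:v}
v(x,t_0)\le C|x-x_0|^4,\qquad|\nabla v(x,t_0)|\le C|x-x_0|^3.
\end{equation}

Split $K=K_r+K^r$ by means of a smooth radial cutoff. We take $K^r$ vanishing in $B_{2r}$ and $K_r$ supported in $\overline{B_{3r}}$, with the derivatives of order $j$ of both bounded by $C_j|y|^{-n-2s-j}$. Set
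\[
H^r(x,t)=f(x)+\int v(y,t)K^r(x-y)\dd y .
\]
This function is smooth in $x$, and
\begin{equation}\label{eq:split}
H(x,t)=H^r(x,t)-v(x,t)\int K^r+\int\big(v(x+y,t)-v(x,t)\big)K_r(y)\dd y .
\end{equation}
If $|x-x_0|\le r$, then $|y-x_0|\le\frac32|x-y|$ on the support of $K^r(x-y)$.

We claim that, for $|x-x_0|\le r$ and $|t-t_0|\le C_1r^2$,
\begin{equation}\label{eq:Ht}
\nabla H^r_t=O(1),\qquad H^r_t=c_{x_0}+O(r),\qquad H_t=c_{x_0}+O(r).
\end{equation}
Indeed, \eqref{eq:w} gives $|\nabla H^r_t|\le C\int\min\{1,|y|^2\}|y|^{-n-2s-1}\dd y\le C$. Since $w$ is Lipschitz, $H^r_t(x_0,t)-H^r_t(x_0,t_0)=O(r^{2-2s})$. Finally, differentiating \eqref{eq:split} in $t$ and using \eqref{eq:w}, we get $H_t-H^r_t=O(r^{2-2s})$. As $2-2s>1$, \eqref{eq:Ht} follows.

\begin{lem}\label{lem:exp}
For each $x_0\in E$ we have
\begin{equation}\label{eq:crit}
f(x_0)+\int v(y,t_0)K(x_0-y)\dd y=0,\qquad\nabla f(x_0)+\int v(y,t_0)\nabla K(x_0-y)\dd y=0.
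\end{equation}
Moreover, there is a quadratic form $q_{x_0}$ such that, for small $y$,
\begin{align*}
\Gamma(x_0+y)&=t_0+q_{x_0}(y)+O(|y|^3),\\
v(x_0+y,t_0)&=\tfrac12\big(c_{x_0}+O(|y|)\big)\big(t_0-\Gamma(x_0+y)\big)_+^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $r=|y|$. By \eqref{eq:v} and \eqref{eq:split}, $H(x_0+y,t_0)=H^r(x_0+y,t_0)+O(r^{4-2s})$. Again by \eqref{eq:v}, $|D^3_xH^r(\cdot,t_0)|\le C$ in $B_r(x_0)$, and for $j\le2$
\[
D_x^jH^r(x_0,t_0)=P_j+O(r^{4-2s-j}),\qquad P_j:=D^jf(x_0)+\int v(y',t_0)D^jK(x_0-y')\dd y'.
\]
Therefore
\[
H(x_0+y,t_0)=P_0+P_1\cdot y+\tfrac12P_2y\cdot y+O(r^3).
\]
Since $H$ and $\nabla H$ vanish at $(x_0,t_0)$, we get $P_0=0$ and $P_1=0$, which is \eqref{eq:crit}.

By \eqref{eq:Ht}, $H(x_0+y,t)=(c_{x_0}+O(r))(t-\Gamma(x_0+y))$ for $|t-t_0|\le C_1r^2$. Taking $t=t_0$ gives the first expansion, with $q_{x_0}(y)=-P_2y\cdot y/(2c_{x_0})$. Integrating $w=H_+$ in time gives the second.
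\end{proof}

Let $x_0,x_1\in E$ be at distance $r$. The quadratic polynomials that approximate $\Gamma$ at these two points differ by $O(r^3)$ in $B_r(x_0)$. Comparing their derivatives, and recalling that $G$ is Lipschitz, we get
\begin{equation}\label{eq:compat}
|\nabla q_{x_0}(x_1-x_0)|\le Cr^2,\qquad\|q_{x_1}-q_{x_0}\|+|c_{x_1}-c_{x_0}|\le Cr .
\end{equation}

We split $E=E_4\cup E_5\cup E_6$, where
\begin{itemize}
\item $x_0\in E_4$ if $q_{x_0}$ takes both signs;
\item $x_0\in E_5$ if $q_{x_0}$ is semidefinite and not zero;
\item $x_0\in E_6$ if $q_{x_0}=0$.
\end{itemize}
By \eqref{eq:compat}, $E$ is tangent at $x_0$ to the kernel of $q_{x_0}$. This kernel has dimension at most $n-6+k$ when $x_0\in E_k$. A set that is tangent at each of its points to a subspace of dimension at most $d$ is covered by countably many $d$-dimensional Lipschitz graphs; see \cite[Lemma 15.13]{Mat95}. Hence, if $E_k\neq\emptyset$,
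\begin{equation}\label{eq:dim}
\dim_{\mathcal H}E_k\le n-6+k .
\end{equation}

On the larger strata, $v$ has better polynomial approximations. By \eqref{eq:v} and Lemma \ref{lem:exp},
\begin{equation}\label{eq:V}
v(x_0+y,t_0)=V_{x_0}(y)+O(|y|^k)\qquad\text{for }x_0\in E_k,
\end{equation}
where $V_{x_0}=0$ if $k=4$ or $k=6$, and $V_{x_0}=\frac12c_{x_0}(-q_{x_0})_+^2$ if $k=5$. In the last case $q_{x_0}$ is semidefinite, so $V_{x_0}$ is either $0$ or $\frac12c_{x_0}q_{x_0}^2$. Thus $V_{x_0}$ is always an even \emph{polynomial}. For $k=5$, \eqref{eq:compat} also gives $|V_{x_1}(y)-V_{x_0}(y)|\le C|x_1-x_0||y|^4$.

\subsection{Singular times}
We use the following theorem of Yomdin.

\begin{thm}[\cite{Yom83}; see also \cite{YC04}]\label{thm:yom}
Let $P$ be a real polynomial of degree at most $d$ in $\R^n$, let $B$ be a ball of radius $r$, and let $\eps>0$. Then $P(B\cap\{|\nabla P|\le\eps\})$ can be covered by $N$ intervals of length $\eps r$, where $N$ depends only on $n$ and $d$.
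\end{thm}

\begin{prop}\label{prop:cover}
Let $k\in\{4,5,6\}$, and let $B$ be a ball of small diameter $r$. Then $\Gamma(E_k\cap B)$ can be covered by $C$ intervals of length $Cr^{k-2s}$.
\end{prop}

\begin{proof}
Fix $x_0\in E_k\cap B$. We first show that
\begin{equation}\label{eq:Dk}
|D^k_xH^r(\cdot,t_0)|\le Cr^{-2s}\quad\text{in }B_r(x_0).
\end{equation}
By \eqref{eq:V}, $v(\cdot,t_0)=\tilde V+g$, where $\tilde V$ is $V_{x_0}(\cdot-x_0)$ times a smooth cutoff at a fixed scale, and $|g|\le C|\cdot-x_0|^k$. We put the derivatives on $\tilde V$ in $\tilde V*K^r$, and on $K^r$ in $g*K^r$. Both terms are then bounded by $C\int_{|y|>2r}|y|^{-n-2s}\dd y$, which proves \eqref{eq:Dk}.

Let $P$ be the Taylor polynomial of degree $k-1$ of $H^r(\cdot,t_0)-H^r(x_0,t_0)$ at $x_0$. Take any $x_1\in E_k\cap B$, and let $t_1=\Gamma(x_1)$. By \eqref{eq:crit} and \eqref{eq:V}, for $i=0,1$,
\[
H^r(x_i,t_i)=-\int v(x_i+y,t_i)K_r(y)\dd y=-\int V_{x_0}K_r+O(r^{k-2s}).
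\]
Similarly, since $V_{x_1}$ is even and $\nabla K_r$ is odd,
\[
\nabla H^r(x_1,t_1)=\int v(x_1+y,t_1)\nabla K_r(y)\dd y=O(r^{k-1-2s}).
\]
We pass from time $t_1$ to time $t_0$ with \eqref{eq:Ht}, and from $H^r$ to $P$ with \eqref{eq:Dk}. This gives
\begin{equation}\label{eq:P}
|c_{x_0}(t_1-t_0)+P(x_1)|+r|\nabla P(x_1)|\le C\big(r^{k-2s}+r|t_1-t_0|\big).
\end{equation}

Now let $I$ be an interval of length $\ell$ that meets $\Gamma(E_k\cap B)$, and choose $x_0$ so that $t_0\in I$. By \eqref{eq:P} and Theorem \ref{thm:yom}, the set $I\cap\Gamma(E_k\cap B)$ is covered by $N$ intervals of length $C(r^{k-2s}+r\ell)$. The whole of $\Gamma(E_k\cap B)$ lies in one interval of length $Cr^2$. Applying the previous step four times, we obtain $N^4$ intervals of length $C(r^{k-2s}+r^6)$.
\end{proof}

A covering argument completes the proof of the last theorem.

\begin{proof}[Proof of Theorem \ref{thm:5}]
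The critical set of $\Gamma$ in $\D$ is a countable union of compact sets, so it is enough to consider one nonempty set $E_k$. Let $\kappa=k-2s$ and $d>n-6+k$. By \eqref{eq:dim}, for every $\eps>0$ we can cover $E_k$ by balls $B_i$ of diameters $r_i\le\eps$ with $\sum r_i^d\le\eps$. Let $I_i\supset\Gamma(E_k\cap B_i)$ be the union of the intervals given by Proposition \ref{prop:cover}.

These intervals show that $\mathcal H^{d/\kappa}(\Gamma(E_k))=0$. If $n\le5$, we deduce
\[
\dim_{\mathcal H}\Gamma(E_k)\le\frac{n-(6-k)}{6-2s-(6-k)}\le\frac n{6-2s}.
\]

If $n\ge6$, then $d>\kappa$, and
\[
\int_\R\sum_ir_i^{d-\kappa}\mathbf 1_{I_i}(t)\dd t\le C\sum_ir_i^d\le C\eps .
\]
The balls $B_i$ with $t\in I_i$ cover $E_k\cap\{\Gamma=t\}$. Letting $\eps\to0$ along a sequence, Fatou's lemma gives $\mathcal H^{d-\kappa}(E_k\cap\{\Gamma=t\})=0$ for almost every $t$. Finally we let $d-\kappa\downarrow n-6+2s$.
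\end{proof}

\appendix
\section{Two tools for higher regularity}\label{s:app}

The first lemma is a Schauder estimate in $\Omega_S$. We use the notation of Section \ref{s:smooth}.

\begin{lem}\label{lem:schauder}
For every $Z\in\mathcal Z$ we have $\|Z\|_{\mathcal Z}\le C\|(\p_t+L)Z\|_{C^\beta(\Omega_S)}$.
\end{lem}

\begin{proof}
Let $g=(\p_t+L)Z$ in $\Omega_S$. Assume $\|g\|_{C^\beta}\le1$, and extend $g$ to $S$ with $\|g\|_{C^\beta(S)}\le C$. By \eqref{eq:mp}, $|Z|\le C$. Lemma \ref{lem:barrier}, with $U=\Omega_S$ and $M'=\eps=0$, gives
\begin{equation}\label{eq:Zb}
|Z(x,t_0)|\le C|x-x_0|\qquad\text{for every contact point }(x_0,t_0)\in S .
\end{equation}

Let $p_\tau$ be the fractional heat kernel, and let
\[
P(\cdot,t)=\int_{t_1}^tp_{t-t'}*g(\cdot,t')\dd t'
\]
be the classical solution of $(\p_t+L)P=g$ in $S$ with $P(\cdot,t_1)=0$. We have $\|p_\tau\|_{L^1}=1$ and $\|\nabla p_\tau\|_{L^1}=C\tau^{-1/(2s)}$. Writing $g$ as its mollification at scale $\tau^{1/(2s)}$ plus a remainder, we get $|\nabla p_\tau*g|\le C\tau^{-(1-\beta)/(2s)}$. Since $1-\beta>2s$,
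\[
|P(x+h,t)-P(x,t)|\le C\int_0^\infty\min\big\{|h|^\beta,\ |h|\tau^{-\frac{1-\beta}{2s}}\big\}\dd\tau=C|h|^\gamma .
\]

For $|h|\le1$, the function $(Z-P)(x+h,t)-(Z-P)(x,t)$ solves the homogeneous equation where both points lie in $\Omega_S$. Elsewhere it is bounded by $C|h|^\gamma$, thanks to \eqref{eq:Zb}. By \eqref{eq:mp}, $Z$ is bounded in $C^\gamma$ with respect to $x$.

Then $LZ$ is bounded, and so is $Z_t=g-LZ$ in $\Omega_S$. Hence $\|Z\|_{C^\gamma(S)}\le C$. This gives $\|LZ\|_{C^\beta(S)}\le C$, and finally $\|Z_t\|_{C^\beta(\Omega_S)}\le C$.
\end{proof}

The second lemma replaces the implicit function theorem when a continuous family of solutions is already known.

\begin{lem}\label{lem:ift}
Let $X,Y$ be Banach spaces, and let $\mathcal N(\theta,U)$ be a $C^\infty$ map from a neighbourhood of $0$ in $\R^m\times X$ to $Y$. Assume that $\|D_U\mathcal N(0,0)V\|\ge c\|V\|$ for all $V\in X$, with $c>0$. If $\theta\mapsto U_\theta$ is continuous, $U_0=0$ and $\mathcal N(\theta,U_\theta)=0$, then $\theta\mapsto U_\theta$ is $C^\infty$ near $0$.
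\end{lem}

\begin{proof}
We use the following fact. If $A_j\to A$ in operator norm, $A$ is bounded below and $A_jV_j\to b$, then $V_j$ converges and its limit solves $AV=b$. Indeed, $V_j$ is bounded, so $AV_j\to b$, and hence $V_j$ is a Cauchy sequence.

For small $\theta$, the operator $A(\theta)=D_U\mathcal N(\theta,U_\theta)$ is bounded below. Let $b_i(\theta)=-\p_{\theta_i}\mathcal N(\theta,U_\theta)$. By the fundamental theorem of calculus,
\[
A_\eps\,\frac{U_{\theta+\eps e_i}-U_\theta}{\eps}=b_\eps,
\]
where $A_\eps\to A(\theta)$ and $b_\eps\to b_i(\theta)$ as $\eps\to0$. By the fact above, $\p_iU$ exists, solves $A\,\p_iU=b_i$, and is continuous.

The same argument shows that if $AV=b$ with $A,b\in C^1$, then $V\in C^1$ and $A\,\p_iV=\p_ib-(\p_iA)V$. By induction, $A,b\in C^k$ implies $V\in C^k$. Therefore $U\in C^k$ implies $\p_iU\in C^k$, for every $k\ge1$.
\end{proof}

\end{document}
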